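\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\dt}{\frac{d}{dt}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The Thomas--Yau criterion for spheres]{The Thomas--Yau existence criterion for Lagrangian spheres in Calabi--Yau surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
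\subjclass[2020]{Primary 53C38, 53D12; Secondary 32Q65, 14J28}
\keywords{Special Lagrangian, almost calibrated, Thomas--Yau conjecture, K3 surface}

\begin{abstract}
We prove that the phase condition of Thomas and Yau implies the existence of a special Lagrangian in the Hamiltonian isotopy class of an almost calibrated Lagrangian sphere in an ALE hyperk\"ahler surface. The same holds in every K3 surface, provided the condition is also imposed on decompositions with multiplicities. An example shows that this proviso is necessary. No symmetry is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Let $(N,J,g)$ be a Calabi--Yau manifold with K\"ahler form $\omega$ and parallel holomorphic volume form $\Omega$. On an oriented Lagrangian submanifold $L$ one has
$$\Omega|_L=e^{i\alpha}d\mu,$$
where $\alpha$ is the Lagrangian angle. One calls $L$ \emph{special} if $\alpha$ is constant, and \emph{almost calibrated} if $|\alpha|<\pi/2$ after $\Omega$ has been multiplied by a unit constant. We always assume that this multiplication has been made. If $L$ is closed and almost calibrated, its \emph{phase} $\phi(L)=\arg\int_L\Omega$ lies between $\min\alpha$ and $\max\alpha$.

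A central problem is to decide which Hamiltonian isotopy classes contain a special Lagrangian. Thomas \cite{thomas} proposed that the obstruction is a decomposition into a graded connected sum $L_1\#L_2$. Thomas and Yau \cite[Conjecture 7.3]{ty} conjectured a sufficient condition: if there is no such decomposition of $L$ with
\begin{equation}\label{star}
\phi(L_1),\ \phi(L_2)\in\bigl(\min_L\alpha,\ \max_L\alpha\bigr),\tag{$\ast$}
\end{equation}
then $L$ is Hamiltonian isotopic to a special Lagrangian, and the mean curvature flow provides the isotopy. Since the examples of Neves \cite{neves}, the conjecture is understood for almost calibrated Lagrangians; see Joyce \cite{joyce}. This paper concerns its existence assertion.

That assertion has been established in symmetric situations, where Lagrangians reduce to plane curves. Thomas and Yau treated invariant spheres in Milnor fibres under further hypotheses, and Lotay and Oliveira \cite{lo1,lo2} treated circle-invariant Lagrangians in Gibbons--Hawking spaces. Without symmetry, Lotay, Schulze and Sz\'ekelyhidi \cite{lss} showed that a sphere which is stable in this sense cannot develop a singularity of the flow whose tangent flow is a pair of transverse planes. Such neck pinches are studied further in \cite{sz}. Other singularities are not excluded by these results. Y.~Li \cite{li} has outlined variational and continuity approaches in all dimensions. In a K3 surface, the Riemann--Roch theorem gives a special Lagrangian cycle \emph{homologous} to a given Lagrangian sphere, as does minimizing area if the minimizer is regular \cite{sw}. This does not answer the question, because homologous spheres need not be Hamiltonian isotopic \cite{knotted}.

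Smoczyk \cite{smoczyk} observed that, after a tangential reparametrization, the Lagrangian mean curvature flow preserves the measure $\cos\alpha\,d\mu$. Together with the maximum principle for $\alpha$, this controls the volume of every measurable set from both sides. We show that both ingredients persist for an elliptic deformation, in which $\alpha$ is prescribed by a function on $N$. In complex dimension two the deformed surfaces are pseudoholomorphic. A bound on the total area is then the only a priori estimate needed, and every way in which the deformation can break down is a decomposition of $L$.

From now on $N$ is a K3 surface with a Ricci-flat K\"ahler metric, or an ALE hyperk\"ahler surface. Its \emph{Lagrangian lattice} is
$$\Lambda=\Bigl\{B\in H_2(N;\Z):\int_B\omega=0\Bigr\}.$$
We say that $L$ \emph{degenerates} to a cycle if a sequence of almost calibrated spheres, all Hamiltonian isotopic to $L$, converges to that cycle as currents and to its support in the Hausdorff distance. For instance, $L_1\#L_2$ tends to $L_1+L_2$ as its neck shrinks.

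\begin{thma}
Let $L\subset N$ be an embedded almost calibrated Lagrangian sphere. Then at least one of the following holds.
\begin{enumerate}[\rm(a)]
\item $L$ is Hamiltonian isotopic to a special Lagrangian sphere.
\item $L$ is Hamiltonian isotopic to a graded connected sum $L_1\#L_2$. Here $L_1,L_2$ are embedded almost calibrated Lagrangian spheres which meet transversally in one point and satisfy \eqref{star}.
\item $L$ degenerates to $m_1L_1+m_2L_2$ with positive integers $m_1,m_2$ and $m_1+m_2\ge3$. Here $L_1,L_2$ are distinct immersed almost calibrated Lagrangian spheres which satisfy \eqref{star}, and their classes span a sublattice of $\Lambda$ that is not negative definite.
\end{enumerate}
\end{thma}

\begin{remark}~
\begin{enumerate}[(i)]
\item If $\Lambda$ is negative definite, (c) cannot occur, so the existence assertion of Thomas and Yau holds for spheres as they stated it. This covers all ALE spaces, including those of types $D$ and $E$. In an arbitrary K3 surface the assertion holds once the decompositions in (c) are admitted.
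\item Cases (b) and (c) can be excluded by a finite computation. In both, $B=[L_1]\in\Lambda$ satisfies
$$B\cdot B\ge-2,\qquad 0<\re\int_B\Omega<\re\int_L\Omega,\qquad \min_L\alpha<\arg\int_B\Omega<\max_L\alpha .$$
Only finitely many classes do so, since the last two conditions bound the self-dual part of $B$ and the first then bounds its anti-self-dual part.
\item We make no claim about the mean curvature flow, about higher genus, or about the alternative volume condition in \cite{ty}. Nor do we determine the order of the two phases in (b), which enters Thomas's slope formulation.
\end{enumerate}
\end{remark}

When no decomposition is homologically possible, the deformation can be carried out in families.

\begin{thmb}
Let $L$ be as in Theorem A and suppose that $[L]$ generates $\Lambda$. Then $N$ contains exactly one special Lagrangian sphere, up to orientation, and every embedded almost calibrated Lagrangian sphere is Hamiltonian isotopic to it. Moreover, the space of embedded oriented Lagrangian spheres on which $\re\Omega>0$ is weakly contractible.
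\end{thmb}

\begin{example}
The hypothesis holds for the Eguchi--Hanson metric on $T^*S^2$. In a K3 surface it holds whenever $[\omega]\in[L]^\perp$ avoids countably many hyperplanes. Thus, in a very general K3 surface containing a Lagrangian sphere, being almost calibrated already determines the Hamiltonian isotopy class.
\end{example}

Finally we show that case (c) cannot be omitted from Theorem A.

\begin{thmc}
There are K3 surfaces containing embedded almost calibrated Lagrangian spheres, with arbitrarily small oscillation of the angle, which are Hamiltonian isotopic neither to a special Lagrangian nor to a one-point connected sum of two embedded Lagrangian spheres.
\end{thmc}

Several of our tools have earlier sources. Special Lagrangian surfaces are holomorphic for a rotated complex structure \cite{hl}. Wolfson \cite{wolfson} combined pseudoholomorphic curves with a continuity method to construct minimal Lagrangian diffeomorphisms. Smoczyk's parametrization is the horizontal lift of Solomon \cite{solomon}. The auxiliary twistor parameter in Lemma \ref{lem regular} is a device familiar from curve counting on K3 surfaces \cite{bl}.

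\section{Basic notations}

Besides $J$, the metric has parallel complex structures $J_1,J_2$ with K\"ahler forms $\re\Omega$ and $\im\Omega$. For $\vartheta\in\R$ put
$$I_\vartheta=\cos\vartheta\,J_1+\sin\vartheta\,J_2 .$$
Its K\"ahler form is $\re(e^{-i\vartheta}\Omega)$. On every oriented unit $2$-plane $P$ one has $\omega(P)^2+|\Omega(P)|^2=1$. By Wirtinger's inequality, $P$ is therefore $I_\vartheta$-complex if and only if it is Lagrangian with angle $\vartheta$.

We apply this pointwise to a \emph{function} $\vartheta:N\to\R$. Then $I_\vartheta$ is an almost complex structure with $c_1=0$, and an immersed oriented surface is $I_\vartheta$-holomorphic exactly when it is Lagrangian with $\alpha=\vartheta$ along it. If $|\vartheta|<\pi/2$, then $\re\Omega$ tames $I_\vartheta$, because $\re\Omega(v,I_\vartheta v)=\cos\vartheta\,|v|^2$.

If $N$ is compact, let $N_0=N$. If $N$ is ALE, let $N_0=\{r<R\}$, where $r$ is the radius function and $R$ is so large that $N_0$ contains the given spheres and $r^2$ is strictly convex near $N\setminus N_0$. Let $\cF$ be the space of smooth functions on $N$ that are constant outside $N_0$. For $\vartheta\in\cF$, the function $r^2$ is strictly $I_\vartheta$-plurisubharmonic near $N\setminus N_0$. Hence all non-constant $I_\vartheta$-holomorphic spheres lie in $N_0$.

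A \emph{simple $I_\vartheta$-sphere} is the image of a somewhere injective $I_\vartheta$-holomorphic map $S^2\to N$. Its class lies in $\Lambda$. We use three standard facts, due to Gromov \cite{gromov} and McDuff; see \cite[Section 2.6 and Chapter 5]{ms}.
\begin{enumerate}[(F1)]
\item A simple $I_\vartheta$-sphere $C$ satisfies $C\cdot C\ge-2$, with equality if and only if it is embedded.
\item Distinct simple $I_\vartheta$-spheres satisfy $C\cdot C'\ge\#(C\cap C')$, with equality if and only if all intersections are transverse.
\item Let $\vartheta_k\to\vartheta$ smoothly in $\cF$, with $|\vartheta|<\pi/2$. A sequence of $I_{\vartheta_k}$-spheres of bounded area in a class $A$ has a subsequence converging to a stable map of genus zero. Its image cycle $\sum m_iC_i$ has class $A$ and connected support, and the $C_i$ are distinct simple $I_\vartheta$-spheres. If the cycle is a single sphere of multiplicity one, the convergence is smooth.
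\end{enumerate}
Embedded Lagrangian spheres have self-intersection $-2$. If $A\cdot A=-2$ and only one $C_i$ occurs in (F3), then $m_1^2\,C_1\cdot C_1=-2$. So $m_1=1$, the limit is embedded, and the convergence is smooth.

Since $H^1(S^2)=0$, every isotopy of embedded Lagrangian spheres is induced by a Hamiltonian isotopy of $N$. In particular, $C^1$-close Lagrangian spheres are Hamiltonian isotopic.

\section{Variations with prescribed angle}

Let $F_t:S^2\to N$ be Lagrangian embeddings with velocity $J\nabla h+W$, where $W$ is tangential. The variation formulas in \cite[Section 3]{smoczyk} read
\begin{equation}\label{eq var}
\dt\alpha=\Delta h+\langle W,\nabla\alpha\rangle,\qquad
\dt d\mu=\bigl(\dv W-\langle\nabla\alpha,\nabla h\rangle\bigr)d\mu .
\end{equation}
The following lemma is Smoczyk's estimate, which is the case $h=\alpha$, for an arbitrary Hamiltonian.

\begin{lemma}\label{lem volume}
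Suppose that $\cos\alpha\ge\epsilon>0$ along an isotopy of Lagrangian spheres. Then the isotopy can be parametrized so that $\cos\alpha\,d\mu$ is independent of $t$, and for every measurable $E\subset S^2$
$$\epsilon\vol_0(E)\le\vol_t(E)\le\epsilon^{-1}\vol_0(E).$$
\end{lemma}

\begin{proof}
By \eqref{eq var},
$$\dt(\cos\alpha\,d\mu)=\dv\bigl(\cos\alpha\,W-\sin\alpha\,\nabla h\bigr)d\mu .$$
Choose $W=\tan\alpha\,\nabla h$. At each time the constant $\int_E\cos\alpha\,d\mu$ lies between $\epsilon\vol_t(E)$ and $\vol_t(E)$.
\end{proof}

A \emph{solution for} $\psi\in\cF$ is a pair $(S,c)$, consisting of an embedded Lagrangian sphere and a real number, such that
\begin{equation}\label{eq main}
\alpha=\psi+c\quad\text{on }S .
\end{equation}

\begin{lemma}\label{lem open}
Let $(S,c)$ be a solution for $\psi_0$. For every $\psi$ sufficiently $C^3$-close to $\psi_0$ there is a unique solution near $(S,c)$. It depends continuously on $\psi$, and smoothly on the parameters in a smooth family.
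\end{lemma}

\begin{proof}
In a Weinstein neighbourhood, the Lagrangians near $S$ are graphs of exact forms $dh$. By \eqref{eq var}, the linearization of \eqref{eq main} in $(h,c)$ is
$$(h,\dot c)\longmapsto\mathcal Lh-\dot c,\qquad \mathcal Lh:=\Delta h-d\psi_0(J\nabla h).$$
As a map $C^{2,\gamma}(S)/\R\times\R\to C^{0,\gamma}(S)$ it has index zero. If $\mathcal Lh=\dot c$, then evaluation at a maximum and at a minimum of $h$ gives $\dot c=0$, and $h$ is constant by the strong maximum principle. So the map is invertible. Apply the implicit function theorem and Schauder regularity.
\end{proof}

For $\psi_0,\psi_1\in\cF$ we write $\psi_t=(1-t)\psi_0+t\psi_1$. The next lemma replaces the parabolic maximum principle.

\begin{lemma}\label{lem range}
Let $(S_t,c(t))$ be a smooth family of solutions for $\psi_t$, with $t$ in a subinterval of $[0,1]$ containing $0$. Put $\vartheta_t=\psi_t+c(t)$. Then
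\begin{equation}\label{eq cdot}
\min_{S_t}(\psi_0-\psi_1)\le c'(t)\le\max_{S_t}(\psi_0-\psi_1),
\end{equation}
and both inequalities are strict unless $\psi_0-\psi_1$ is constant on $S_t$. On all of $N$,
\begin{equation}\label{eq range}
\min_N\vartheta_0-t\osc\psi_1\le\vartheta_t\le\max_N\vartheta_0+t\osc\psi_1 .
\end{equation}
\end{lemma}

\begin{proof}
Differentiating \eqref{eq main} gives
$$\Delta h-d\psi_t(J\nabla h)=c'-(\psi_0-\psi_1)\quad\text{on }S_t .$$
By the strong maximum principle, the right hand side either changes sign or vanishes identically. This proves the first statement. Integrating \eqref{eq cdot} yields
\begin{align*}
\vartheta_t&\le(1-t)\max\psi_0+t\max\psi_1+c(0)+t(\max\psi_0-\min\psi_1)\\
&=\max\vartheta_0+t\osc\psi_1 .
\end{align*}
The lower bound is proved in the same way.
\end{proof}

\begin{lemma}\label{lem closed}
Let $(S_0,c_0)$ be a solution for $\psi_0$, and suppose that
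$$\max_N|\psi_0+c_0|+\osc\psi_1<\frac\pi2 .$$
Then one of the following holds.
\begin{enumerate}[\rm(i)]
\item The solution extends to a smooth family of solutions for $\psi_t$, $t\in[0,1]$.
\item It extends to $[0,T)$ for some $T\le1$, the functions $\vartheta_t$ converge to some $\vartheta_T$, and a sequence $S_{t_k}$ with $t_k\uparrow T$ converges to a cycle containing at least two distinct simple $I_{\vartheta_T}$-spheres.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem open}, if (i) fails then the family has a maximal interval $[0,T)$. By \eqref{eq cdot}, $c(t)$ converges as $t\uparrow T$. By \eqref{eq range}, $\cos\vartheta_t$ has a positive lower bound, so Lemma \ref{lem volume} bounds the areas and (F3) applies.

If the limit contained only one simple sphere $C$, then $C$ would be embedded and the convergence smooth. Then $(C,c(T))$ would be a solution for $\psi_T$. By the uniqueness in Lemma \ref{lem open}, the family through it would agree with ours at $t_k$ for large $k$, and hence on $[t_k,T)$. This contradicts maximality.
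\end{proof}

\section{Degenerations of spheres}

Call a pair $(\psi_0,\psi_1)$ \emph{regular} if, for all $(t,c)\in\R^2$, there are at most two simple $I_{\psi_t+c}$-spheres, and both are immersed whenever there are two. The structures $I_\vartheta$ are far from generic, so the usual transversality theorem does not apply directly.

\begin{lemma}\label{lem regular}
Regular pairs are dense in $\cF\times\cF$ in the $C^\infty$ topology.
\end{lemma}

\begin{proof}
We perturb a given pair within a separable Banach space of smooth functions which vanish outside $N_0$. We choose this space to contain non-negative bump functions with arbitrarily small support around each point of $N_0$, as in Floer's $C_\varepsilon$ construction. For $|s|<\pi/2$ put
$$I_{\vartheta,s}=\cos s\,I_\vartheta+\sin s\,J .$$
The integral of $\omega$ over an $I_{\vartheta,s}$-holomorphic sphere is $\sin s$ times its area. So non-constant spheres with class in $\Lambda$ exist only for $s=0$.

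Fix $k\in\{2,3\}$ and classes $B_1,\dots,B_k\in\Lambda$. Consider all tuples
$$(u_1,s_1,\dots,u_k,s_k,t,c,\psi_0,\psi_1)$$
in which $u_i$ is a somewhere injective $I_{\psi_t+c,s_i}$-holomorphic sphere of class $B_i$, and the images are distinct. We claim that the linearization of these equations is onto.

The linearization has closed range of finite codimension. Let $(\xi_1,\dots,\xi_k)$ annihilate the range. Each $\xi_i$ solves the adjoint Cauchy--Riemann equation and is therefore smooth. Fix $i$, drop this index, and write $\vartheta=\psi_t+c$, $I=I_\vartheta$ and $I'=I_{\vartheta+\pi/2}$. In conformal coordinates $(x,y)$ the equation is
$$\mathcal E:=u_y-Iu_x=0,$$
and $\xi$ is a vector field along $u$ with $\int\langle\xi,\delta\mathcal E\rangle\,dx\,dy=0$ for all variations. At immersed points, $u_x,Iu_x,I'u_x,Ju_x$ is an orthogonal frame. We use four kinds of variation.

\emph{Tangential variations of $u$.} A variation $du(X)$ gives a constant multiple of $du(\bar\partial X)$. Since $\bar\partial$ is surjective on $TS^2$, the field $\xi$ is pointwise orthogonal to $u_x$ and $Iu_x$.

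\emph{Variations of $\vartheta$.} These give $\delta\mathcal E=-\delta\vartheta\,I'u_x$, and $\delta\vartheta=(1-t)\delta\psi_0+t\delta\psi_1$ can be any of our bump functions. The injective points of $u$ whose images lie on no other $u_j$ form an open dense set \cite[Section 2.5]{ms}. Hence $\xi\perp I'u_x$ everywhere. Thus $\xi=\lambda Ju_x$ for a function $\lambda$ on the set $U$ of immersed points. This set is the complement of finitely many points, so it is connected.

\emph{Variations $V$ of $u$ supported in $U$.} Since $\omega(v,Iv)=0$ for all $v$, every map satisfies $\omega(u_x,u_y)=\langle Ju_x,\mathcal E\rangle$. Linearizing at $\mathcal E=0$ gives
$$\langle Ju_x,\delta\mathcal E\rangle\,dx\wedge dy=\delta(u^*\omega)=d\bigl(\omega(V,du)\bigr).$$
The $1$-form $\omega(V,du)$ is arbitrary, so $d\lambda=0$ and $\lambda$ is constant.

\emph{The variation of $s$.} It gives $\delta\mathcal E=-Ju_x$. Hence $\lambda\int|du|^2=0$, and $\xi=0$. This proves the claim.

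By the Sard--Smale theorem, for a dense set of pairs $(\psi_0,\psi_1)$ the linearization in the remaining variables is onto as well, for all of the countably many choices of classes. The linearized Cauchy--Riemann operator $D_{u_i}$ has index $4$, because $c_1=0$. Counting the variables $s_i,t,c$, we find that the kernel at any solution has dimension $5k+2$.

On the other hand, let $Z_i$ be the number of zeros of $du_i$, with multiplicity. The kernel of $D_{u_i}$ contains $du_i(X)$ for every meromorphic vector field $X$ whose poles are bounded by these zeros; see \cite{is}. These fields form a space of real dimension $6+2Z_i$. Therefore
$$5k+2\ge6k+2\sum_iZ_i .$$
This is impossible for $k=3$, and it forces $Z_1=Z_2=0$ for $k=2$.
\end{proof}

We recall the connected sum \cite{polterovich,graded,ty}. Let $L_1,L_2$ be embedded Lagrangian spheres which meet transversally in a single point $p$ and have the same angle $\theta$ there. Choose Darboux coordinates centred at $p$ in which they are planes $P_1,P_2$. These planes are complex lines for $I_\theta$, and the conics
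$$Q=\{e^{\zeta}v+e^{-\zeta}w:\zeta\in\C\},\qquad v\in P_1\setminus\{0\},\quad w\in P_2\setminus\{0\},$$
are Lagrangian cylinders, the Lawlor necks. Up to scaling, exactly two of them are exact. Cutting off the potentials on the ends of a small exact neck and gluing it in gives the graded sums $L_1\#L_2$ and $L_2\#L_1$. The next lemma is an elliptic counterpart of the neck analysis in \cite{lss}.

\begin{lemma}\label{lem neck}
Suppose that embedded $I_{\vartheta_k}$-spheres $S_k$ converge as in {\rm(F3)} to $L_1+L_2$, where $L_1,L_2$ are embedded and meet transversally in a single point $p$. Then, along a subsequence, $S_k$ is Hamiltonian isotopic to $L_1\#L_2$ or to $L_2\#L_1$.
\end{lemma}

\begin{proof}
The limiting stable map has two components joined at $p$, since a constant component would need three nodes. Thus $S_k$ converges smoothly away from $p$. In the Darboux chart it contains a conformally parametrized neck of small energy,
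$$u_k:[-R_k,R_k]\times S^1\to\R^4,\qquad R_k\to\infty .$$
Write $\zeta=s+iy$ and $\rho=e^{s-R_k}+e^{-s-R_k}$. By the exponential decay on long cylinders \cite[Lemma 4.7.3]{ms} and interior estimates, $u_k-u_k(0)$ and its derivatives are $O(\rho^{3/4})$. Freeze the almost complex structure at $u_k(0)$. Then $\bar\partial u_k$ and its derivatives are $O(\rho^{3/2})$.

Expand in a Fourier series in $y$. Integrate the modes $|n|\le1$ from $s=0$, the modes $n\ge2$ from the right end, and the modes $n\le-2$ from the left end. This gives
\begin{equation}\label{eq neck}
u_k=q_k+e^{\zeta-R_k}v_k+e^{-\zeta-R_k}w_k+O(\rho^{3/2})\quad\text{in }C^1,
\end{equation}
with $q_k\to0$ and $v_k,w_k$ bounded. At its two ends, $u_k$ converges to parametrizations of embedded discs in $L_1$ and $L_2$. Along a subsequence, therefore, $v_k\to v\in P_1\setminus\{0\}$ and $w_k\to w\in P_2\setminus\{0\}$. After applying Hamiltonian diffeomorphisms that are translations near $p$ and tend smoothly to the identity, we may assume $q_k=0$. Then $e^{R_k}u_k$ converges locally in $C^1$ to a conic $Q$.

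The waist of the neck bounds a disc in $S_k$. Closing this disc up inside the chart gives a cycle homologous to $L_1$, so the waist has zero Liouville period. Hence $Q$ is exact.

Fix a large $s_0$. Outside the part $|s|<s_0$ of the neck, $S_k$ consists of two graphs of closed $1$-forms over the complements of small discs in $L_1$ and $L_2$. These complements are discs, so the forms are exact. Their slopes, and their heights divided by the distance to $p$, are at most $Ce^{-2s_0}+o(1)$. This follows from \eqref{eq neck} where $\rho$ is small, and from smooth convergence elsewhere.

Cut off the two potentials, normalized by constants, on an annulus with radii comparable to $e^{s_0-R_k}$. Linear interpolation keeps the graphs small, hence disjoint, so it is an isotopy of embedded Lagrangian spheres. The resulting sphere agrees with $L_1\cup L_2$ outside a small ball. Inside that ball, after rescaling, it is $C^1$-close to the correspondingly cut off neck $Q$. It is therefore Hamiltonian isotopic to the connected sum defined by $Q$.
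\end{proof}

\noindent\textbf{Proof of Theorem A.}
Suppose that $L$ is not special and that neither (b) nor (c) holds. Put
$$A=[L],\qquad\phi=\phi(L),\qquad a=\min_L\alpha,\qquad b=\max_L\alpha .$$
All solutions considered below, except for the auxiliary family in Step 4, are Hamiltonian isotopic to $L$.

\smallskip\noindent\emph{Step 1. Moving the angle into the open interval.}
Extend $\alpha$ to a function $\psi_0\in\cF$ with values in $[a,b]$, and take $\psi_1=0$. By Lemmas \ref{lem open} and \ref{lem range}, the solution $(L,0)$ extends to small $t$, and $a<c'(0)<b$. So $(1-t)\psi_0+c(t)$ takes its values in $(a,b)$ for small $t>0$. We obtain $\delta>0$ and a solution $(S,c)$ for some $\psi$ such that $\psi+c$ has values in $[a+3\delta,b-3\delta]$. In particular $\phi$ lies in this interval.

\smallskip\noindent\emph{Step 2. Continuation.}

\smallskip\noindent\textbf{Claim.} \emph{Let $(S,c)$ be a solution for $\psi_0$ such that $\psi_0+c$ has values in $(a+\delta,b-\delta)$, and let $\osc\psi_1<\delta$. After an arbitrarily small perturbation of $(\psi_0,\psi_1)$, the solution near $(S,c)$ extends to all $t\in[0,1]$.}

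\smallskip
By Lemmas \ref{lem open} and \ref{lem regular} we may assume that the pair is regular. If the claim fails, Lemma \ref{lem closed} and regularity give a limit cycle $m_1L_1+m_2L_2$ with exactly two components, both immersed. By \eqref{eq range} their angles lie in $(a,b)$. Hence they are almost calibrated and satisfy \eqref{star}. The support is connected, so $\ell:=L_1\cdot L_2\ge1$ by (F2). Also
\begin{equation}\label{eq square}
-2=m_1^2\,L_1\cdot L_1+m_2^2\,L_2\cdot L_2+2m_1m_2\,\ell .
\end{equation}

If $m_1=m_2=1$, then \eqref{eq square} and (F1) force $L_i\cdot L_i=-2$ and $\ell=1$. The spheres are embedded and meet transversally in one point, so Lemma \ref{lem neck} gives (b).

If the span of $[L_1]$ and $[L_2]$ is negative definite, then $L_i\cdot L_i=-2$ by (F1) and because the self-intersections are even. Moreover $(L_1+L_2)^2=2\ell-4$ is negative, since $\re\Omega$ is positive on $L_1+L_2$ and this class is therefore non-zero. So $\ell=1$, and \eqref{eq square} becomes $m_1^2-m_1m_2+m_2^2=1$. Thus $m_1=m_2=1$ again.

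In the remaining case (c) holds. All cases are excluded by our assumption, which proves the claim.

\smallskip\noindent\emph{Step 3. The limit at constant angle.}
Let $\cW=\{\psi\in\cF:\|\psi\|_{C^3}<\varepsilon\}$ with $\varepsilon\le\delta/2$. By Steps 1 and 2, there are solutions for a dense set of $\psi\in\cW$. The phase $\phi$ lies in the range of the angle of any such solution. Hence $|c-\phi|\le\max|\psi|$, and $\psi+c$ has values in $(a+2\delta,b-2\delta)$.

Take solutions for a sequence $\psi_k\to0$. Lemma \ref{lem volume} bounds their areas, so a subsequence converges to a cycle $\sum m_iC_i$ of $I_\phi$-spheres. Since $A\cdot A<0$, some component $C$ satisfies $A\cdot C<0$. Then $C\cdot C<0$ by (F2). Being even, this number is $-2$, and $C$ is embedded by (F1).

If $[C]=A$, integration of $\re\Omega$ shows that the cycle is just $C$. The convergence is then smooth, and (a) holds. It remains to exclude $[C]\ne A$.

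\smallskip\noindent\emph{Step 4. The limit is irreducible.}
Assume $[C]\ne A$. The pair $(C,\phi)$ is a solution for $\psi=0$. After decreasing $\varepsilon$, Lemma \ref{lem open} gives solutions $(C(\psi),\tilde c(\psi))$ depending continuously on $\psi\in\cW$. Any solution $(S,c)$ in the class $A$ for $\psi\in\cW$ satisfies
\begin{equation}\label{eq wall}
c\ne\tilde c(\psi).
\end{equation}
Otherwise $S$ and $C(\psi)$ would be distinct $I_{\psi+c}$-spheres with negative intersection number, contrary to (F2).

Fix such a solution for some $\psi_0\in\cW$, and suppose first that $c>\tilde c(\psi_0)$. Choose $\psi_1\in\cW$ which vanishes on $C$ and is positive elsewhere. Then $(C,\phi)$ is a solution for $\psi_1$, so $\tilde c(\psi_1)=\phi$.

Apply the claim to $(\psi_0,\psi_1)$. The perturbed segments lie in $\cW$, so by \eqref{eq wall} the inequality $c>\tilde c$ persists along them. We obtain solutions $(S_k,c_k)$ for functions $\psi_1^k\to\psi_1$ with $c_k>\tilde c(\psi_1^k)$. A subsequence converges to a cycle in the class $A$ whose angle is $\psi_1+c_\infty$, where $c_\infty\ge\phi$. Integrating over this cycle gives
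$$0=\im\Bigl(e^{-i\phi}\int_A\Omega\Bigr)=\int\sin(\psi_1+c_\infty-\phi)\,d\mu .$$
The integrand is non-negative, and it is positive off $C$. So the cycle is supported on $C$ and $A=m[C]$ with $m\ge1$. Both classes have square $-2$, hence $m=1$, a contradiction.

If instead $c<\tilde c(\psi_0)$, the same argument applies with $-\psi_1$ in place of $\psi_1$. This completes the proof. \hfill$\square$

\medskip\noindent\textbf{Proof of Theorem B.}
Let $A=[L]$. Every Lagrangian sphere has class $\pm A$. If $|\vartheta|<\pi/2$, every simple $I_\vartheta$-sphere has positive $\re\Omega$-area, so its class is a positive multiple of $A$. A cycle in the class $A$ therefore has only one component, and case (ii) of Lemma \ref{lem closed} never occurs.

Let $L_x$ be a continuous family of embedded Lagrangian spheres with $\re\Omega>0$, parametrized by a compact space. Using tubular neighbourhoods of uniform radius and a cut-off function, extend their angles to functions $\psi_x\in\cF$ with $|\psi_x|<\pi/2$ which depend continuously on $x$. Apply Lemma \ref{lem closed} to the pairs $(\psi_x,0)$. The resulting isotopies exist for $t\in[0,1]$ and keep $\re\Omega>0$ by \eqref{eq range}. They depend continuously on $x$ by Lemma \ref{lem open}.

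Each of them ends at an $I_{\phi(L)}$-sphere in the class $A$. There is only one such sphere, by (F2) and $A\cdot A<0$. So the family is null-homotopic. The same argument, after rotating $\Omega$ and choosing the orientation, applies to any almost calibrated sphere. \hfill$\square$

\section{A sphere that breaks with multiplicity}

The example is obtained by moving a special Lagrangian across a wall of stability. We distinguish the two sides of the wall by Floer cohomology, with a degree argument of the kind used in \cite{ty}.

For graded Lagrangian spheres $K,S$ in a K3 surface, the $\Z$-graded Floer cohomology $HF^*(K,S)$ over the Novikov field is defined and is invariant under graded Hamiltonian isotopies \cite{graded}, \cite[Section 8]{quartic}. Its Euler characteristic is $-K\cdot S$. A transverse intersection point has degree
$$\frac1\pi\bigl(\beta_1+\beta_2+\alpha_K-\alpha_S\bigr),$$
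where $\beta_1,\beta_2\in(0,\pi)$ are the characteristic angles. Let $K,S$ be special Lagrangian with $0<|\phi(K)-\phi(S)|<\pi$. After a small perturbation which makes them transverse, this formula shows that the Floer complex is concentrated in degrees
\begin{equation}\label{eq degrees}
\{0,1\}\quad\text{if }\phi(K)<\phi(S),\qquad\{1,2\}\quad\text{if }\phi(K)>\phi(S).
\end{equation}
This holds for every choice of auxiliary data.

\medskip\noindent\textbf{Proof of Theorem C.}
Let $e_1,f_1,e_2,f_2$ be standard bases of two orthogonal hyperbolic planes in the K3 lattice. The vectors
$$B_1=e_1-f_1,\qquad B_2=e_2-f_2+3f_1$$
span a primitive sublattice $\Lambda$ with $B_i\cdot B_i=-2$ and $B_1\cdot B_2=3$. It has signature $(1,1)$. The vectors $H=B_1+B_2$ and $E=B_1-B_2$ are orthogonal, with squares $2$ and $-10$.

Choose orthogonal vectors $w,v\in\Lambda^\perp\otimes\R$ of square $2$ such that the only lattice vectors orthogonal to $w$ are those of $\Lambda$. No vector of square $-2$ is orthogonal to both $w$ and $H$, since it would be a multiple of $E$. The surjectivity of the period map, the local Torelli theorem and Yau's theorem \cite[Chapters 6--8]{huybrechts} give hyperk\"ahler structures, depending smoothly on a small parameter $\varepsilon$, with
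$$[\omega]=w,\qquad[\re\Omega_\varepsilon]=H,\qquad[\im\Omega_\varepsilon]=\sqrt{1+5\varepsilon^2}\,v+\varepsilon E .$$
By Moser's theorem we may take $\omega$ independent of $\varepsilon$. The Lagrangian lattice is $\Lambda$, and
\begin{equation}\label{eq charge}
\int_{xB_1+yB_2}\Omega_\varepsilon=(x+y)+5i\varepsilon(y-x).
\end{equation}

A class in $\Lambda$ of square $-2$ and phase $\phi\in(-\pi/2,\pi/2)$ has type $(1,1)$ for $I_\phi$. By Riemann--Roch it is represented by an effective divisor, whose components lie in $\Lambda$ and have phase $\phi$. If this divisor is reduced and irreducible, it is an embedded special Lagrangian sphere, and it is the only one in its class.

For $B_i$ the divisor is reduced and irreducible, because $H\cdot B_i=1$. We obtain special Lagrangian spheres $K_i(\varepsilon)$. They form a smooth family by the argument of Lemma \ref{lem open}, with $\Omega$ as the parameter. So their graded Hamiltonian isotopy classes $K_i$ do not depend on $\varepsilon$.

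Now let $A=3B_1+B_2$. Then
$$A\cdot A=-2,\qquad A\cdot B_1=-3,\qquad A\cdot B_2=7 .$$
For $\varepsilon\ne0$ the map \eqref{eq charge} is injective on $\Lambda\otimes\R$, so all classes with the phase of $A$ are positive multiples of $A$. Hence $A$ contains a unique special Lagrangian sphere $S_\varepsilon$.

Fix a small $\varepsilon>0$, and regard $L=S_\varepsilon$ as a Lagrangian in $(N,\omega,\Omega_{-\varepsilon})$. Its angle is $O(\varepsilon)$, so it is almost calibrated with small oscillation. It is not a one-point connected sum of two embedded Lagrangian spheres. Indeed, their classes would span a negative definite sublattice of rank two in the indefinite rank two lattice $\Lambda$.

Suppose that $L$ is Hamiltonian isotopic to a special Lagrangian. This must be $S_{-\varepsilon}$. The isotopy preserves orientations, so it shifts the grading by an even integer. By \eqref{eq degrees} and $K_2\cdot A=7$, each of the groups $HF^*(K_2,S_{\pm\varepsilon})$ is non-zero in degree $1$ and vanishes in all other odd degrees. So the shift is zero.

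By \eqref{eq charge}, $\phi(K_1)<\phi(S_\varepsilon)$ for $\Omega_\varepsilon$. Hence $HF^*(K_1,S_\varepsilon)$ lives in degrees $0$ and $1$. Its Euler characteristic is $3$, so $HF^0(K_1,S_\varepsilon)\ne0$. For $\Omega_{-\varepsilon}$ the order of the phases is reversed, and \eqref{eq degrees} gives $HF^0(K_1,S_{-\varepsilon})=0$. This contradicts the invariance of Floer cohomology. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{bl} J.~Bryan and N.~C.~Leung, \emph{The enumerative geometry of K3 surfaces and modular forms}, J. Amer. Math. Soc. \textbf{13} (2000), 371--410.

\bibitem{gromov} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

\bibitem{hl} R.~Harvey and H.~B.~Lawson, \emph{Calibrated geometries}, Acta Math. \textbf{148} (1982), 47--157.

\bibitem{huybrechts} D.~Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

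\bibitem{is} S.~Ivashkovich and V.~Shevchishin, \emph{Structure of the moduli space in a neighborhood of a cusp-curve and meromorphic hulls}, Invent. Math. \textbf{136} (1999), 571--602.

\bibitem{joyce} D.~Joyce, \emph{Conjectures on Bridgeland stability for Fukaya categories of Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow}, EMS Surv. Math. Sci. \textbf{2} (2015), 1--62.

\bibitem{li} Y.~Li, \emph{Thomas--Yau conjecture and holomorphic curves}, arXiv:2203.01467.

\bibitem{lo1} J.~D.~Lotay and G.~Oliveira, \emph{Special Lagrangians, Lagrangian mean curvature flow and the Gibbons--Hawking ansatz}, J. Differential Geom. \textbf{126} (2024), 1121--1184.

\bibitem{lo2} J.~D.~Lotay and G.~Oliveira, \emph{Neck pinch singularities and Joyce conjectures in Lagrangian mean curvature flow with circle symmetry}, J. Eur. Math. Soc.

\bibitem{lss} J.~D.~Lotay, F.~Schulze and G.~Sz\'ekelyhidi, \emph{Neck pinches along the Lagrangian mean curvature flow of surfaces}, arXiv:2208.11054.

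\bibitem{ms} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem{neves} A.~Neves, \emph{Finite time singularities for Lagrangian mean curvature flow}, Ann. of Math. (2) \textbf{177} (2013), 1029--1076.

\bibitem{polterovich} L.~Polterovich, \emph{The surgery of Lagrange submanifolds}, Geom. Funct. Anal. \textbf{1} (1991), 198--210.

\bibitem{sw} R.~Schoen and J.~Wolfson, \emph{Minimizing area among Lagrangian surfaces: the mapping problem}, J. Differential Geom. \textbf{58} (2001), 1--86.

\bibitem{knotted} P.~Seidel, \emph{Lagrangian two-spheres can be symplectically knotted}, J. Differential Geom. \textbf{52} (1999), 145--171.

\bibitem{graded} P.~Seidel, \emph{Graded Lagrangian submanifolds}, Bull. Soc. Math. France \textbf{128} (2000), 103--149.

\bibitem{quartic} P.~Seidel, \emph{Homological mirror symmetry for the quartic surface}, Mem. Amer. Math. Soc. \textbf{236} (2015), no.~1116.

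\bibitem{smoczyk} K.~Smoczyk, \emph{Local non-collapsing of volume for the Lagrangian mean curvature flow}, Calc. Var. Partial Differential Equations \textbf{58} (2019).

\bibitem{solomon} J.~P.~Solomon, \emph{The Calabi homomorphism, Lagrangian paths and special Lagrangians}, Math. Ann. \textbf{357} (2013), 1389--1424.

\bibitem{sz} G.~Sz\'ekelyhidi, \emph{Generic neck pinch singularities along 2D Lagrangian mean curvature flow}, arXiv:2602.15771.

\bibitem{thomas} R.~P.~Thomas, \emph{Moment maps, monodromy and mirror manifolds}, in: Symplectic geometry and mirror symmetry (Seoul, 2000), World Scientific, 2001, 467--498.

\bibitem{ty} R.~P.~Thomas and S.-T.~Yau, \emph{Special Lagrangians, stable bundles and mean curvature flow}, Comm. Anal. Geom. \textbf{10} (2002), 1075--1113.

\bibitem{wolfson} J.~Wolfson, \emph{Minimal Lagrangian diffeomorphisms and the Monge--Amp\`ere equation}, J. Differential Geom. \textbf{46} (1997), 335--373.

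\end{thebibliography}

\end{document}
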